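\documentclass[leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Ricci-flat $K3$ surfaces and automorphic functions]
{Ricci-flat $K3$ surfaces, curvature integrals, and automorphic functions on the moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express Borcherds' automorphic function on the moduli space of Ricci-flat $K3$ surfaces in terms of the curvature, the Green operator and the harmonic $2$-forms of the metric. We also prove that the curvature of every such metric is at most a universal constant times $\vol/m^{3}$, where $m$ is the least area of a holomorphic curve. The exponent is optimal.
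\end{abstract}

\maketitle

\section{Introduction}\label{sect:1}

Let $g$ be a Ricci-flat metric of volume one on a $K3$ surface $X$. Then $g$ is hyperk\"ahler, and its curvature tensor reduces to the anti-self-dual Weyl tensor $W$. Let $\Lambda$ be the $K3$-lattice and let $\Gr$ be the Grassmannian of positive $3$-planes in $\Lambda_{\R}$. By Yau's theorem \cite{Yau} and the Torelli theorem, $g$ is determined by its period $z\in\Gr$, the span of its K\"ahler classes.

Write $\tau=x+iy$ and $q=e^{2\pi i\tau}$, and let $\lambda_{z}$ be the projection of $\lambda\in\Lambda$ to $z$. For a modular form $f$ of weight $-8$, Borcherds \cite{Borcherds} defined the regularized integral
\begin{equation}\label{eqn:lift}
\Phi(z,f):=\int^{\rm reg}_{SL_{2}(\Z)\backslash\mathfrak{H}}
f(\tau)\,y^{3/2}\sum_{\lambda\in\Lambda}q^{-\lambda^{2}/2}e^{-2\pi y\lambda_{z}^{2}}\,\frac{dx\,dy}{y^{2}}.
\end{equation}
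In \cite[Example 15.1]{Borcherds} he observed that $\Phi(z,E_{4}/\eta^{24})$ is a function on the moduli space of Ricci-flat $K3$ surfaces, singular exactly at the orbifold metrics. He raised the problem of recovering this function from the metric, with a regularized determinant of the Laplacian as the candidate. For metrics with an anti-symplectic involution, an equivariant form of the problem was solved by Yoshikawa and Ma--Yoshikawa \cite{Yoshikawa04}, \cite{MaYoshikawa}.

The aim of this paper is to recover Borcherds' function from an arbitrary Ricci-flat metric. Our formula involves curvature integrals; we make no assertion about determinants. Let $G$ be the Green operator of $d^{*}d$ on functions and let $\beta_{1},\dots,\beta_{19}$ be an $L^{2}$-orthonormal basis of the harmonic anti-self-dual $2$-forms. Set
\begin{align*}
\cE(g)&:=\int_{X}\Big(|W|^{2}\,G|W|^{2}+\frac{1}{30}|\nabla W|^{2}\Big)dv,\\
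\cW(g)&:=\sum_{a=1}^{19}\int_{X}\Big(|\beta_{a}|^{2}\,G|W|^{2}+\frac{1}{2}|\nabla\beta_{a}|^{2}\Big)dv.
\end{align*}
Let $E_{k}$ be the Eisenstein series with constant term $1$, and set $\widehat{E}_{2}:=E_{2}-3/(\pi y)$.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:A}
For every Ricci-flat $K3$ surface $(X,g)$ of volume one with period $z$,
$$
\cE(g)=\frac{32\pi^{3}}{5}\,\Phi\Big(z,\frac{E_{4}+5\widehat{E}_{2}^{2}}{\eta^{24}}\Big),
\qquad
\cW(g)=\frac{\pi}{3}\,\Phi\Big(z,\frac{E_{4}+11\widehat{E}_{2}^{2}}{\eta^{24}}\Big).
$$
In particular, Borcherds' function is given by
$$
\Phi\Big(z,\frac{E_{4}}{\eta^{24}}\Big)=\frac{55}{192\pi^{3}}\,\cE(g)-\frac{5}{2\pi}\,\cW(g).
$$
\end{theorem}

Both terms of $\cE(g)$ have non-negative integral. Hence Theorem~\ref{thm:A} gives an a priori estimate for Yau's metric in terms of its period. Set $A(\lambda):=(2\lambda_{z}^{2})^{1/2}$. By a \emph{holomorphic curve} we mean a compact curve which is holomorphic for one of the parallel complex structures of $g$. Such a curve of class $\lambda$ has area $A(\lambda)$. Let $m(g)$ be the least area of a holomorphic curve, and set
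$$
\Sigma(g):=\{\lambda\in\Lambda\setminus\{0\};\ \lambda^{2}\in\{0,-2\},\ A(\lambda)\leq1\}.
$$

\begin{theorem}[Sect.\,\ref{sect:6}]\label{thm:B}
There are universal constants $C,C'$ such that every Ricci-flat $K3$ surface $(X,g)$ of volume one satisfies
$$
\frac{8\pi}{m(g)}\leq\max_{X}|W|
\leq C\Big(1+\sum_{\lambda\in\Sigma(g)}\frac{1}{A(\lambda)}\Big)
\leq\frac{C'}{m(g)^{3}}.
$$
Neither of the exponents $1$ and $3$ of $m(g)$ can be improved.
\end{theorem}

The lower bound is elementary; the content of the theorem is the upper bound. The possible limits of Ricci-flat $K3$ surfaces are described in \cite{Anderson}, \cite{OdakaOshima}, \cite{SunZhang}, \cite{OuyangTian}. Rates of curvature blow-up are available for families obtained by gluing, such as those of \cite{GrossWilson}, \cite{Foscolo}, \cite{CVZ}, \cite{HSVZ}. To our knowledge, no explicit upper bound valid on the whole moduli space was known.

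We prove Theorem~\ref{thm:A} by comparing the differential equations and the singularities of the two sides, a scheme applied to analytic torsion in \cite{Yoshikawa04}, \cite{Yoshikawa12}. Our equations hold along hyperbolic $3$-spaces in $\Gr$. A dense set of these have compact quotients, so the proof needs no analysis of collapsing metrics.

Several ingredients are known in string theory. The forms $\eta^{-24}$, $E_{2}\eta^{-24}$ and $(E_{4}+5E_{2}^{2})\eta^{-24}$ occur in the heterotic elliptic genus \cite{LNSW} and in the Katz--Klemm--Vafa formula \cite{KKV}. Kiritsis--Obers--Pioline \cite{KOP} and Lin--Shao--Wang--Yin \cite{LSWY} identified quartic couplings of string theory on $K3$ with theta lifts of $\eta^{-24}$, and \cite{LSWY} derives second order equations for them from supersymmetry. Our auxiliary function $u$ is a geometric counterpart of these couplings. To reach the curvature, we treat $W$ as a harmonic $2$-form with values in a bundle of Lie algebras.

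The paper proceeds as follows. Sect.\,\ref{sect:2} introduces the invariants. In Sect.\,\ref{sect:3} we derive their differential equations on the moduli space, and in Sect.\,\ref{sect:4} we determine their singularities. Theorem~\ref{thm:A} is proved in Sect.\,\ref{sect:5} and Theorem~\ref{thm:B} in Sect.\,\ref{sect:6}.

\section{Ricci-flat $K3$ surfaces and the invariant $\cE$}\label{sect:2}

We refer to \cite[Ch.\,12.K]{Besse} and \cite{Huybrechts} for the standard facts about $K3$ surfaces. Let $(X,g)$ be a Ricci-flat $K3$ surface of volume one. It carries parallel self-dual forms $\omega_{1},\omega_{2},\omega_{3}$ with $\omega_{i}\wedge\omega_{j}=2\delta_{ij}\,dv$. Norms of forms are normalized by $|\omega_{i}|^{2}=2$. Let $\Lambda^{-}$ be the bundle of anti-self-dual $2$-forms. We normalize the curvature operator so that it is the identity on the unit sphere. Then $W$ is a symmetric trace-free endomorphism of $\Lambda^{-}$, $|W|^{2}=\tr W^{2}$ and $|{\rm Rm}|=2|W|$.

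On every manifold we use the sign convention $\Delta=-\nabla^{*}\nabla$. If $\alpha$ is a harmonic anti-self-dual form, the Weitzenb\"ock formulae (cf.\ \cite{Besse}, \cite{Derdzinski}) and the Gauss--Bonnet theorem give
\begin{equation}\label{eqn:weitz}
\Delta\alpha=-2W\alpha,\qquad
\Delta W=-6W^{2}+2|W|^{2}\,{\rm id},\qquad
\int_{X}|W|^{2}dv=192\pi^{2}.
\end{equation}
Consequently,
\begin{equation}\label{eqn:cubic}
\frac{1}{2}\int_{X}|\nabla\alpha|^{2}=\int_{X}\langle W\alpha,\alpha\rangle,
\qquad
\frac{1}{30}\int_{X}|\nabla W|^{2}=\frac{1}{5}\int_{X}\tr W^{3}.
\end{equation}
The Green operator is defined by $-\Delta Gf=f-\int_{X}f$ and $\int_{X}Gf=0$. Besides $\cE$, we shall use
\begin{equation}\label{eqn:uw}
u:=\int_{X}|\alpha|^{2}\,G|\alpha|^{2},
\qquad
w:=\int_{X}|\alpha|^{2}\,G|W|^{2}+\frac{1}{2}\int_{X}|\nabla\alpha|^{2}.
\end{equation}

Identify $H^{2}(X,\Z)$ with $\Lambda$. Then $A(\lambda)^{2}=\sum_{i}\langle\lambda,[\omega_{i}]\rangle^{2}$, and
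\begin{equation}\label{eqn:majorant}
\|\lambda\|^{2}:=\lambda_{z}^{2}-\lambda_{z^{\perp}}^{2}=A(\lambda)^{2}-\lambda^{2}
\end{equation}
is a positive definite form for which $\Lambda$ has covolume one.

\begin{lemma}\label{lem:curves}
One has $m(g)=\min\{A(\lambda);\ \lambda\in\Lambda\setminus\{0\},\ \lambda^{2}\geq-2\}$ and $\max_{X}|W|\geq8\pi/m(g)$.
\end{lemma}

\begin{proof}
The minimum exists by \eqref{eqn:majorant}. An irreducible curve has square at least $-2$. Conversely, let $\lambda\neq0$ and $\lambda^{2}\geq-2$. Choose a parallel complex structure for which $\lambda$ has type $(1,1)$. By Riemann--Roch, $\lambda$ or $-\lambda$ is effective. This proves the first assertion.

If $m(g)\geq2$, the second assertion follows from \eqref{eqn:weitz}. Otherwise a curve of least area is irreducible of square at most $m(g)^{2}/2<2$. It is therefore a smooth rational curve or a fiber of an elliptic fibration. In the latter case some fiber is singular. In both cases there is a rational curve of area at most $m(g)$. Its normalization is a possibly branched minimal sphere, of total curvature at least $4\pi$. By the Gauss equation, its curvature is at most the ambient sectional curvature, which is at most $|W|/2$.
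\end{proof}

\section{The differential equations on the moduli space}\label{sect:3}

\subsection{The moduli space and its slices}\label{subsect:3.1}
We give $T_{z}\Gr={\rm Hom}(z,z^{\perp})$ the Hilbert--Schmidt metric. A \emph{root} is a vector $\delta\in\Lambda$ with $\delta^{2}=-2$, and its \emph{wall} is $H_{\delta}:=\{z\in\Gr;\ z\perp\delta\}$. The walls have codimension $3$ and form a locally finite family. Let $\Gr^{o}$ be their complement.

The points of $\Gr^{o}$ are exactly the periods of marked Ricci-flat $K3$ surfaces of volume one. The period determines the marked metric up to isometry and the sign of the marking, and locally the metric depends smoothly on it. Set
$$
\mathcal{S}:=\{(z,\xi);\ z\in\Gr,\ \xi\in z^{\perp},\ \xi^{2}=-1\},
\qquad
\mathcal{S}^{o}:=\mathcal{S}|_{\Gr^{o}}.
$$
For $(z,\xi)\in\mathcal{S}^{o}$, let $\alpha$ be the harmonic representative of $\sqrt{2}\,\xi$. It is anti-self-dual and $\int_{X}|\alpha|^{2}=2$. In this way $u,w,\cE$ become smooth $O(\Lambda)$-invariant functions on $\mathcal{S}^{o}$, even in $\xi$.

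For a subspace $V\subset\Lambda_{\R}$ of signature $(3,1)$, the \emph{slice} $\HH_{V}:=\{z\in\Gr;\ z\subset V\}$ is a totally geodesic hyperbolic $3$-space of curvature $-1$. We lift it to $\mathcal{S}$ by taking for $\xi$ a unit normal of $z$ in $V$. These lifts foliate $\mathcal{S}$. Let $\Delta_{V}$ be the Laplacian of $\HH_{V}$.

\begin{theorem}\label{thm:pde}
On $\HH_{V}\cap\Gr^{o}$, the following equations hold:
\begin{equation}\label{eqn:system}
(\Delta_{V}-15)u=0,\qquad
(\Delta_{V}-3)w=576\pi^{2}u,\qquad
(\Delta_{V}+1)\cE=384\pi^{2}w.
\end{equation}
\end{theorem}

The rest of this section is devoted to the proof.

\subsection{Preliminaries}\label{subsect:3.2}
We identify vectors with $1$-forms, and let a $2$-form $\beta$ act on a $1$-form $\rho$ by $\beta\rho:=\iota_{\rho}\beta$. Then $\omega_{i}$ acts as a complex structure $I_{i}$. We set $I_{0}:=1$. For $\beta,\beta'\in\Lambda^{-}$ and $i=1,2,3$, the following identities are immediate in a standard frame:
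\begin{equation}\label{eqn:algebra}
\begin{gathered}
I_{i}\beta=\beta I_{i},\qquad \beta\beta'+\beta'\beta=-\langle\beta,\beta'\rangle,\\
\rho\wedge\beta=*(\beta\rho),\qquad I_{i}\rho\wedge\omega_{i}=*\rho,\qquad
I_{i}\rho\wedge\beta=-\beta\rho\wedge\omega_{i},\\
I_{i}\rho\wedge I_{i}\rho'\wedge\beta=\rho\wedge\rho'\wedge\beta=-\langle\beta\rho,\rho'\rangle\,dv.
\end{gathered}
\end{equation}

Let $E$ be a Euclidean vector bundle with a metric connection whose curvature $R$ is anti-self-dual. We write $d$ also for the covariant exterior derivative. For an $E$-valued $1$-form $\zeta$, set $R\cdot\zeta:=\sum_{k}R(v_{k},\cdot)\zeta(v_{k})$, where $(v_{k})$ is an orthonormal frame. Define
$$
\square\zeta:=\Delta\zeta-2R\cdot\zeta,
\qquad
\mathcal{R}(E):=\sum_{i=0}^{3}I_{i}\,d\,C^{\infty}(E).
$$

\begin{lemma}\label{lem:hodge}
\begin{itemize}
\item[(1)] The four summands of $\mathcal{R}(E)$ are mutually $L^{2}$-orthogonal for any parallel bilinear form on $E$.
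\item[(2)] The image of $\square$ lies in $\mathcal{R}(E)$, and $\square\,ds=d\Delta s$ for every section $s$. If $E$ is trivial and flat, $\mathcal{R}(E)$ contains all $1$-forms.
\item[(3)] Let $\zeta\in\mathcal{R}(E)$ and $\Div\zeta=0$. If $d(I_{i}ds_{i}-\zeta)\wedge\omega_{i}=0$ for $i=1,2,3$, then $\zeta=\sum_{i=1}^{3}I_{i}ds_{i}$.
\end{itemize}
\end{lemma}

\begin{proof}
For $i\neq0$ we have $\Div(I_{i}\zeta)\,dv=-d\zeta\wedge\omega_{i}$. Since $R\wedge\omega_{i}=0$, it follows that $\Div(I_{i}ds)=0$. This gives (1).

The endomorphism $\sum_{i=0}^{3}\langle\cdot,I_{i}v_{l}\rangle I_{i}v_{k}$ is the identity if $k=l$, and it is the action of $-2(v_{k}\wedge v_{l})^{-}$ otherwise. Since ${\rm Ric}=0$, we get the Weitzenb\"ock formula $\sum_{i=0}^{3}I_{i}\,d\Div(I_{i}^{-1}\zeta)=\square\zeta$. Together with $b_{1}(X)=0$, it gives (2).

In (3), the form $\zeta':=\zeta-\sum I_{i}ds_{i}\in\mathcal{R}(E)$ satisfies $\Div(I_{i}\zeta')=0$ for $0\leq i\leq3$. Hence it is orthogonal to $\mathcal{R}(E)$, and so it vanishes.
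\end{proof}

Let $\mathfrak{g}:=\R e_{0}\oplus\Lambda^{-}$ be the bundle of Lie algebras in which $e_{0}$ is central and parallel, and the bracket on $\Lambda^{-}$ is the commutator of endomorphisms. The bracket extends to a Poisson bracket $\{\,,\}$ on the commutative algebra $\Sym\mathfrak{g}$. For forms with values in $\Sym\mathfrak{g}$, the operations $\wedge$, $\langle\,,\rangle$ and $\beta\rho$ are combined with the product of $\Sym\mathfrak{g}$, and $\{\,,\}$ is combined with the wedge product.

Choose a local frame $J_{1},J_{2},J_{3}$ of $\Lambda^{-}$ with $J_{a}J_{b}=-\delta_{ab}+\epsilon_{abc}J_{c}$. Repeated indices $a,\dots,f$ are summed from $1$ to $3$. We write $e_{a}$ for $J_{a}$ regarded as a section of $\mathfrak{g}$, so that $\{e_{a},e_{b}\}=2\epsilon_{abc}e_{c}$. The element $\mathbf{c}:=e_{a}e_{a}$ is central and parallel.

Write $\alpha=\alpha_{a}J_{a}$ and $WJ_{a}=W_{ab}J_{b}$. Let the $1$-forms $p_{a}$ and $p_{ab}$ be the components of $\nabla\alpha$ and $\nabla W$. The equation $d\alpha=0$ and the Bianchi identity read $J_{a}p_{a}=0$ and $J_{a}p_{ad}=0$. Multiplying them by $J_{c}$, we get
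\begin{equation}\label{eqn:closed}
\epsilon_{abc}p_{c}=J_{b}p_{a}-J_{a}p_{b},
\qquad
\epsilon_{abc}p_{cd}=J_{b}p_{ad}-J_{a}p_{bd}.
\end{equation}
The curvature of $TX$ is the $\mathfrak{g}$-valued form $F:=-\frac{1}{2}W_{ab}J_{a}\,e_{b}$. Set $\phi_{0}:=-G|\alpha|^{2}$ and
\begin{equation}\label{eqn:fields}
\begin{aligned}
B&:=\alpha\,e_{0}+F,\qquad\qquad \phi:=\phi_{0}e_{0}+\tfrac{1}{2}\alpha_{a}e_{a},\\
\Psi&:=-\phi_{0}e_{0}^{2}-\alpha_{a}e_{0}e_{a}+\tfrac{1}{6}(G|W|^{2})\,\mathbf{c}+\tfrac{1}{12}W_{ab}e_{a}e_{b},\\
P&:=\langle B,B\rangle=|\alpha|^{2}e_{0}^{2}-2W_{ab}\alpha_{a}e_{0}e_{b}+\tfrac{1}{2}(W^{2})_{ab}e_{a}e_{b}.
\end{aligned}
\end{equation}
Then $B$ is closed and anti-self-dual, and $d^{2}=\{B,\cdot\}$. By \eqref{eqn:weitz},
\begin{equation}\label{eqn:poisson}
\Delta\phi=\langle B,\alpha\rangle-2e_{0},
\qquad
\Delta\Psi=P_{0}-P,
\qquad
P_{0}:=2e_{0}^{2}+32\pi^{2}\mathbf{c}.
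\end{equation}
We abbreviate
$$
\vartheta:=\{\phi,\Psi\},\qquad \mu:=\{d\phi,\Psi\},\qquad \nu:=\{\phi,d\Psi\},\qquad
Z:=\sum_{k}\{\nabla_{v_{k}}\phi,\nabla_{v_{k}}\Psi\},
$$
so that $d\vartheta=\mu+\nu$. If $\beta$ is closed and anti-self-dual, then $\Div(\beta\,ds)\,dv=\{B,s\}\wedge\beta$ for every section $s$. Together with \eqref{eqn:poisson}, this yields
\begin{equation}\label{eqn:div}
\begin{gathered}
\Div(\alpha\,ds)=\{s,\Delta\phi\},\qquad
\Div(B\,d\phi)=\tfrac{1}{2}\{\phi,P\},\qquad
\Div(B\,d\phi_{0})=0,\\
\Div\mu=Z+\{\Delta\phi,\Psi\},\qquad
\Div\nu=Z-\{\phi,P\}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:zeta}
The $1$-forms
$$
\zeta_{1}:=2\alpha\,d\phi-2\{\phi,d\phi\}+B\,d\phi_{0},
\qquad
\zeta_{2}:=\alpha\,d\Psi+\mu-\nu-2B\,d\phi
$$
are divergence-free and lie in $\mathcal{R}(\mathfrak{g})$ and $\mathcal{R}(\Sym^{2}\mathfrak{g})$, respectively.
\end{lemma}

\begin{proof}
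The first assertion follows from \eqref{eqn:div}. For the second, the components along $e_{0}$, $e_{0}^{2}$ and $\mathbf{c}$ are covered by Lemma~\ref{lem:hodge} (2).

For the other components, consider the parallel $\mathfrak{g}$-valued $2$-form $\sigma:=J_{c}\,e_{c}$. We have $R\cdot\zeta=-\frac{1}{2}W_{ab}J_{a}\{e_{b},\zeta\}$ and $\Delta\,ds=d\Delta s+2R\cdot ds$. Since $W$ is symmetric and trace-free, $W_{ab}\epsilon_{bdc}J_{a}J_{d}=-W_{cf}J_{f}$. Hence
\begin{equation}\label{eqn:box}
\square(\sigma\,ds)=\sigma\,d\Delta s+4F\,ds+2W_{ab}\epsilon_{acf}J_{f}\{e_{b},ds\}\,e_{c}.
\end{equation}
By \eqref{eqn:closed} and \eqref{eqn:box}, the $\Lambda^{-}$-component of $\zeta_{1}$ is
$$
\alpha_{a}(J_{a}p_{c}-\epsilon_{abc}p_{b})e_{c}+F\,d\phi_{0}
=\tfrac{1}{4}\sigma\,d|\alpha|^{2}+F\,d\phi_{0}
=\tfrac{1}{4}\square(\sigma\,d\phi_{0}).
$$
By \eqref{eqn:fields}, the $e_{0}\Lambda^{-}$-component of $\zeta_{2}$ is $-2e_{0}$ times this form.

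It remains to treat $\zeta_{2}$ modulo $e_{0}$ and $\mathbf{c}$; we write $\equiv$ for equality in this sense. Set
\begin{align*}
\kappa_{1}&:=\alpha_{a}J_{a}p_{cd}\,e_{c}e_{d},&
\kappa_{2}&:=\alpha_{a}J_{c}p_{ad}\,e_{c}e_{d},\\
\kappa_{3}&:=W_{ad}J_{c}p_{a}\,e_{c}e_{d},&
\kappa_{4}&:=W_{ac}J_{a}p_{d}\,e_{c}e_{d}.
\end{align*}
By \eqref{eqn:closed} and \eqref{eqn:fields},
$$
\alpha\,d\Psi\equiv\tfrac{1}{12}\kappa_{1},\qquad
B\,d\phi\equiv-\tfrac{1}{4}\kappa_{4},\qquad
\mu\equiv\tfrac{1}{6}(\kappa_{3}-\kappa_{4}),\qquad
\nu\equiv\tfrac{1}{6}(\kappa_{1}-\kappa_{2}).
$$
Thus $\zeta_{2}+\frac{1}{2}d\vartheta\equiv\frac{1}{12}(\kappa_{2}+3\kappa_{3}+3\kappa_{4})$.

Now take $s=\alpha_{d}e_{d}$ in \eqref{eqn:box}. The three terms on the right are congruent to $-2(\kappa_{2}+\kappa_{3})$, $-2\kappa_{4}$ and $-4(\kappa_{3}+\kappa_{4})$. For the last one we use $J_{e}p_{e}=0$ and
$$
W_{ab}\epsilon_{afc}\epsilon_{bed}=W_{ec}\delta_{fd}+W_{df}\delta_{ce}-W_{ef}\delta_{cd}-W_{cd}\delta_{ef}.
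$$
Hence $\zeta_{2}\equiv-\frac{1}{2}d\vartheta-\frac{1}{24}\square(\sigma\,ds)$, and Lemma~\ref{lem:hodge} (2) applies.
\end{proof}

\subsection{One parameter families of Ricci-flat metrics}\label{subsect:3.3}
Fix $(z,\xi)\in\mathcal{S}^{o}$, set $V:=z\oplus\R\xi$, and fix $i\in\{1,2,3\}$. On the complex surface $(X,I_{i})$, write $d^{c}:=I_{i}d=\sqrt{-1}(\bar\partial-\partial)$ on sections. For small $t$, let $\omega=\omega(t)$ be the Ricci-flat K\"ahler form in the class $\cosh t\,[\omega_{i}]+\sinh t\,[\alpha]$. Its volume form does not depend on $t$. The periods of these three families are unit speed geodesics of $\HH_{V}$, mutually orthogonal at $z$.

A dot denotes $d/dt$. The form $\dot\omega$ is closed and primitive of type $(1,1)$, and its class is $\sqrt{2}\,\xi(t)$. Thus $\dot\omega=\alpha(t)$, and $\dot g=g(S\,\cdot,\cdot)$ with $S=-\alpha I_{i}$. The class of $\dot\alpha$ is $[\omega]$. Differentiating $\alpha\wedge\omega=0$, we find $\dot\alpha=\omega+dd^{c}\phi_{0}$.

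We identify the Hermitian bundles $(TX,I_{i},g(t))$ by the unitary maps $k(t)$ with $\dot k=-\frac{1}{2}Sk$ and $k(0)=1$. This also identifies the bundles $\mathfrak{g}$ for different $t$. In this gauge, the derivative of the Chern connection is $\partial S-\frac{1}{2}dS=\frac{1}{2}d^{c}(I_{i}S)$, and $I_{i}S=\alpha_{a}e_{a}$. Hence, for all $t$,
\begin{equation}\label{eqn:first}
\dot\omega=\alpha,\qquad \dot d=\{d^{c}\phi,\cdot\},\qquad \dot B=dd^{c}\phi+e_{0}\,\omega.
\end{equation}
For a section $s$ depending on $t$, we get $(d^{c}s)^{\textstyle\cdot}=d^{c}\dot s-\{d\phi,s\}$. By \eqref{eqn:algebra} and $B\wedge\omega=0$, it follows that
\begin{equation}\label{eqn:varlap}
(dd^{c}s\wedge\omega)^{\textstyle\cdot}
=d\big(d^{c}\dot s-\alpha\,ds+2\{\phi,ds\}\big)\wedge\omega.
\end{equation}

Equations \eqref{eqn:poisson} can be written as
$$
dd^{c}\phi\wedge\omega=-B\wedge\alpha-2e_{0}\,dv,
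\qquad
dd^{c}\Psi\wedge\omega=B\wedge B+P_{0}\,dv.
$$
By \eqref{eqn:first} and \eqref{eqn:algebra}, the derivatives of the right-hand sides are $d(\alpha\,d\phi+B\,d\phi_{0})\wedge\omega$ and $-2d(B\,d\phi)\wedge\omega$. Since $dd\vartheta\wedge\omega=0$, \eqref{eqn:varlap} gives
$$
d(d^{c}\dot\phi-\zeta_{1})\wedge\omega=0,
\qquad
d(d^{c}\dot\Psi-\zeta_{2})\wedge\omega=0.
$$

From now on we set $t=0$, we indicate the family by a subscript $i$, and sums over $i$ run from $1$ to $3$. By Lemmas~\ref{lem:hodge} (3) and \ref{lem:zeta},
\begin{equation}\label{eqn:key}
\sum_{i}I_{i}\,d\dot\phi_{i}=\zeta_{1},
\qquad
\sum_{i}I_{i}\,d\dot\Psi_{i}=\zeta_{2}.
\end{equation}
Set $v:=\nabla\phi_{0}$, $\gamma_{i}:=I_{i}\,d\phi$ and $\gamma:=2\alpha\,d\phi+\{\phi,d\phi\}$. We have $\ddot g_{i}=g+\nabla^{2}\phi_{0}+I_{i}^{*}\nabla^{2}\phi_{0}$. Differentiating \eqref{eqn:first} and using \eqref{eqn:key}, we obtain
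\begin{equation}\label{eqn:second}
\begin{gathered}
\sum_{i}\ddot g_{i}=(|\alpha|^{2}+1)g+\mathcal{L}_{v}g,
\qquad
\sum_{i}\ddot d_{i}=\{\gamma+\iota_{v}B,\cdot\},\\
\sum_{i}\ddot B_{i}=d\gamma+\sum_{i}\{\gamma_{i},\gamma_{i}\}+3e_{0}\,\alpha+d\iota_{v}B.
\end{gathered}
\end{equation}

\subsection{Proof of Theorem~\ref{thm:pde}}\label{subsect:3.4}
Fix $x\in\R$. Let $\av\colon\Sym\mathfrak{g}\to\R$ be the map which sets $e_{0}=x$ and averages over the unit sphere $e_{1}^{2}+e_{2}^{2}+e_{3}^{2}=1$. It is parallel and $\mathfrak{g}$-invariant. For sections or $1$-forms, set $(\rho,\rho'):=\int_{X}\av\langle\rho,\rho'\rangle\,dv$. The bracket with a section of $\mathfrak{g}$ is skew for this symmetric pairing.

On the sphere, $e_{a}e_{b}$ has average $\delta_{ab}/3$, and $(M_{ab}e_{a}e_{b})^{2}$ has average $2|M|^{2}/15$ if $M$ is symmetric and trace-free. Hence
\begin{equation}\label{eqn:U}
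U:=(d\Psi,d\Psi)=x^{4}u+\frac{x^{2}}{3}w+\frac{1}{36}\cE.
\end{equation}

\par{\bf (Step 1)} Consider the functional
$$
\mathcal{I}(g,d,B,\Psi):=-2\int_{X}\av(\Psi\,B\wedge B)-2\int_{X}\av(P_{0}\Psi)\,dv-(d\Psi,d\Psi)
$$
of an arbitrary metric, connection, $\mathfrak{g}$-valued $2$-form and section of $\Sym^{2}\mathfrak{g}$. It is quadratic in $\Psi$. By \eqref{eqn:poisson}, our $\Psi$ is a critical point, with critical value $U$. Therefore $\ddot U_{i}=\ddot{\mathcal{I}}_{i}+2(d\dot\Psi_{i},d\dot\Psi_{i})$, where $\ddot{\mathcal{I}}_{i}$ is taken with $\Psi$ fixed. By \eqref{eqn:key} and Lemma~\ref{lem:hodge} (1),
\begin{equation}\label{eqn:sum}
\Delta_{V}U=\sum_{i}\ddot{\mathcal{I}}_{i}+2(\zeta_{2},\zeta_{2}).
\end{equation}

The second derivatives \eqref{eqn:second} enter $\sum\ddot{\mathcal{I}}_{i}$ linearly. The terms containing $v$ are the infinitesimal action of the horizontal lift of $v$. Since $\mathcal{I}$ is invariant under this action and $\Psi$ is critical, we may delete these terms. We do so, and denote by $\mathcal{I}_{1},\mathcal{I}_{2},\mathcal{I}_{3}$ the resulting contributions of the three terms of $\mathcal{I}$. The summed second derivative of $dv$ is now $-\Delta\phi_{0}\,dv=(2-|\alpha|^{2})\,dv$. Thus
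\begin{equation}\label{eqn:I2}
\mathcal{I}_{2}=-2(P_{0}\,d\Psi,d\phi_{0}).
\end{equation}

\par{\bf (Step 2)} The first derivatives of $g^{-1}dv$ and $d\Psi$ are $\alpha I_{i}\,dv$ and $I_{i}\mu$. Their summed second derivatives are $(|\alpha|^{2}+1)g^{-1}dv$ and $\{\gamma,\Psi\}$. By the Jacobi identity, $\{\gamma,\Psi\}=2\alpha\mu+\{\phi,\mu\}-\{d\phi,\vartheta\}$. Therefore
$$
-\mathcal{I}_{3}=U+2(\alpha\,d\Psi,\alpha\,d\Psi)+8(\alpha\,d\Psi,\mu)+6(\mu,\mu)-2(\mu,\nu)+2(Z,\vartheta).
$$
Set $\zeta_{3}:=\alpha\,d\Psi+\mu-\nu$. Integrating by parts and using \eqref{eqn:div}, we get
\begin{align*}
\mathcal{I}_{3}+2(\zeta_{3},\zeta_{3})
&=-U-(d\vartheta,\,4\alpha\,d\Psi+4\mu-2\nu)-2(Z,\vartheta)\\
&=-U+2(\vartheta,\{\phi,P\})
=-U-4(\mu+\nu,B\,d\phi).
\end{align*}
Now $\zeta_{2}=\zeta_{3}-2B\,d\phi$, and $B(B\,d\phi)=-\frac{1}{2}P\,d\phi$ by \eqref{eqn:algebra}. Hence
\begin{equation}\label{eqn:I3}
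\begin{aligned}
\mathcal{I}_{3}+2(\zeta_{2},\zeta_{2})
={}&-U+8(d\Psi,\alpha B\,d\phi)+4(P\,d\phi,d\phi)\\
&-12(\mu,B\,d\phi)+4(\nu,B\,d\phi).
\end{aligned}
\end{equation}

\par{\bf (Step 3)} We claim that
\begin{equation}\label{eqn:CS}
\sum_{i}\gamma_{i}\wedge d\gamma_{i}
=*\big(2\Delta\phi\,d\phi-d\langle d\phi,d\phi\rangle+\{\phi,B\}\,d\phi\big).
\end{equation}
For a $1$-form $\rho$ and a $2$-tensor $H$, consider $\sum_{i,k,l}H_{kl}\,I_{i}\rho\wedge v_{k}\wedge I_{i}v_{l}$. If $H$ is symmetric, this equals $2*(\tr H\,\rho-H(\cdot,\rho))$, as one checks for $H=v_{1}\otimes v_{1}$. If $H\in\Lambda^{-}$, it vanishes because $I_{i}H$ is symmetric. Now $\nabla d\phi=H+\frac{1}{2}\{B,\phi\}$ with $H$ symmetric, and $d\langle d\phi,d\phi\rangle=2H(\cdot,d\phi)+\{\phi,B\}\,d\phi$. This proves \eqref{eqn:CS}.

We have $d\gamma_{i}\wedge d\gamma_{i}=d(\gamma_{i}\wedge d\gamma_{i})+\gamma_{i}\wedge\{B,\gamma_{i}\}$ and $B\wedge d\gamma=\Div(B\gamma)\,dv$. By \eqref{eqn:poisson}, \eqref{eqn:first}, \eqref{eqn:second} and \eqref{eqn:CS}, we get
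$$
\sum_{i}(\dot B_{i}\wedge\dot B_{i}+B\wedge\ddot B_{i})
=(\Div\zeta_{4}+3e_{0}\Delta\phi)\,dv+3\,\Xi,
$$
where
\begin{align*}
\zeta_{4}&:=2\Delta\phi\,d\phi-d\langle d\phi,d\phi\rangle+2B\alpha\,d\phi+\{\phi,B\,d\phi\},\\
\Xi&:=d\phi\wedge\{B,d\phi\}+B\wedge\{d\phi,d\phi\}.
\end{align*}
Write $B=\sum B^{k}e_{k}$ and $d\phi=\sum\rho^{k}e_{k}$ with $0\leq k\leq3$. Then $\Xi=\sum B^{k}\wedge\rho^{l}\wedge\rho^{n}\,\{e_{k}e_{l},e_{n}\}$. By the invariance of $\av$ and \eqref{eqn:algebra}, $\int_{X}\av(\Psi\,\Xi)=-(\mu,B\,d\phi)$. Integration by parts now gives
\begin{equation}\label{eqn:I1}
\begin{aligned}
\mathcal{I}_{1}={}&8\big(d\Psi,(\Delta\phi+B\alpha)\,d\phi\big)+4\big((P_{0}-P)\,d\phi,d\phi\big)+12(e_{0}\,d\Psi,d\phi)\\
&+12(\mu,B\,d\phi)-4(\nu,B\,d\phi).
\end{aligned}
\end{equation}

\par{\bf (Step 4)} By \eqref{eqn:algebra} and \eqref{eqn:poisson}, $\Delta\phi+B\alpha+\alpha B=-2e_{0}$. Substituting \eqref{eqn:I2}, \eqref{eqn:I3} and \eqref{eqn:I1} into \eqref{eqn:sum}, we obtain
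$$
(\Delta_{V}+1)U=-4(e_{0}\,d\Psi,d\phi)+4(P_{0}\,d\phi,d\phi)-2(P_{0}\,d\Psi,d\phi_{0}).
$$
Let $w_{1},w_{2}$ be the two terms of $w$ in \eqref{eqn:uw}. By \eqref{eqn:fields},
$$
(d\Psi,d\phi)=-x^{3}u-\frac{x}{6}w,\quad
(d\phi,d\phi)=x^{2}u+\frac{w_{2}}{12},\quad
(d\Psi,d\phi_{0})=-x^{2}u-\frac{w_{1}}{6}.
$$
Under $\av$, $P_{0}$ acts as the scalar $2x^{2}+32\pi^{2}$. Hence
$$
(\Delta_{V}+1)U=16x^{4}u+x^{2}\Big(\frac{4}{3}w+192\pi^{2}u\Big)+\frac{32\pi^{2}}{3}w.
$$
Comparing the coefficients of the powers of $x$ with \eqref{eqn:U}, we get \eqref{eqn:system}. \qed

\section{The singularity of $\cE$}\label{sect:4}

\begin{theorem}\label{thm:sing}
Let $(z_{0},\xi_{0})\in\mathcal{S}$, and assume that $\pm\delta$ are the only roots orthogonal to $z_{0}$. Set $\ell:=\langle\delta,\xi_{0}\rangle$. As $(z,\xi)\in\mathcal{S}^{o}$ tends to $(z_{0},\xi_{0})$,
\begin{equation}\label{eqn:sing}
A(\delta)\cdot(u,w,\cE)\longrightarrow
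\Big(\frac{\ell^{4}}{3\pi},\ 8\pi\ell^{2},\ \frac{384\pi^{3}}{5}\Big).
\end{equation}
Moreover, $A(\delta)\max_{X}|W|$ stays bounded.
\end{theorem}

\begin{proof}
Let $(z_{j},\xi_{j})\to(z_{0},\xi_{0})$. Let $g_{j}$, $\alpha_{j}$ be the corresponding metrics and forms, and let $A_{j}$ be the corresponding values of $A(\delta)$. It suffices to prove the assertions along a subsequence.

\par{\bf (Step 1)} By \cite[Lemma 6.9]{OdakaOshima} (see also \cite{Anderson}), the diameter is bounded as long as the period stays in a compact subset of $\Gr$. Hence balls of radius $r\leq1$ have volume between $cr^{4}$ and $Cr^{4}$. By the heat kernel estimates of \cite{LiYau}, the Green kernels satisfy
\begin{equation}\label{eqn:green}
|G(p,p')|\leq C\,{\rm dist}(p,p')^{-2}
\end{equation}
uniformly in $j$. This inequality is scale invariant.

By Lemma~\ref{lem:curves}, $K_{j}:=\max|W_{g_{j}}|$ tends to infinity. Set $\tilde g_{j}:=K_{j}g_{j}$. For any choice of base points, a subsequence of $(X,\tilde g_{j})$ converges smoothly to a complete hyperk\"ahler manifold $Y$ with Euclidean volume growth and $\int_{Y}|W|^{2}<\infty$. By \cite{BKN}, $Y$ is ALE. By \cite{Kronheimer}, either $Y$ is flat $\R^{4}$, or $H_{2}(Y,\Z)$ is a non-zero negative definite root lattice. If this lattice has rank one, $Y$ is the Eguchi--Hanson space.

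For large $j$, $H_{2}(Y,\Z)$ embeds isometrically in $\Lambda$, and the image $\delta'$ of any of its roots satisfies $A(\delta')=O(K_{j}^{-1})$ at $z_{j}$. By \eqref{eqn:majorant} these images lie in a fixed finite set. Hence $\delta'=\pm\delta$ for large $j$, and every non-flat limit is the Eguchi--Hanson space. Two non-flat limits cannot arise from base points whose distance tends to infinity, since $\delta^{2}\neq0$.

Choose base points $o_{j}$ at which $|W|$ is maximal, and let $Y$ be the limit. Then $K_{j}A_{j}$ tends to the area $A_{Y}$ of the exceptional sphere of $Y$. This proves the last assertion.

\par{\bf (Step 2)} In this step all quantities refer to $\tilde g_{j}$. The $L^{2}$-norms of $W$ and $\alpha_{j}$ are scale invariant. By elliptic estimates, the $\alpha_{j}$ are bounded with all derivatives. Since $\R^{4}$ has no non-zero $L^{2}$ harmonic forms, Step 1 implies
\begin{equation}\label{eqn:tail}
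\lim_{r\to\infty}\limsup_{j\to\infty}\sup_{X\setminus B(o_{j},r)}\big(|W|+|\alpha_{j}|\big)=0.
\end{equation}
The $\alpha_{j}$ converge to an $L^{2}$ harmonic form $\alpha_{Y}$ on $Y$, with integral $\pm\sqrt{2}\,\ell$ over the exceptional sphere. By \eqref{eqn:tail}, the integrals of $\langle W\alpha_{j},\alpha_{j}\rangle$ and $\tr W^{3}$ converge to the corresponding integrals over $Y$.

If $|f|\leq\epsilon$ and $\|f\|_{L^{1}}\leq M$, then \eqref{eqn:green} and Bishop's inequality give $|Gf|\leq C(\epsilon r^{2}+Mr^{-2})$ for every $r>0$. Thus $|Gf|\leq C\sqrt{\epsilon M}$. By \eqref{eqn:tail}, we may therefore cut off $|W|^{2}$ and $|\alpha_{j}|^{2}$ outside a large ball with an arbitrarily small error in the terms involving $G$.

Suppose that $f_{j}\to f$ smoothly, with supports in a fixed ball about $o_{j}$. Then $|Gf_{j}|\leq C(1+{\rm dist}(o_{j},\cdot))^{-2}$, and the mean value of $f_{j}$ tends to zero. Hence $Gf_{j}$ converges to the unique decaying solution of $-\Delta\psi=f$ on $Y$.

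Passing from $g_{j}$ to $\tilde g_{j}$ divides $u,w,\cE$ by $K_{j}$. Thus the limit in \eqref{eqn:sing} is $A_{Y}(u_{Y},w_{Y},\cE_{Y})$, where the invariants of $Y$ are defined by means of the decaying Green operator and the right-hand sides of \eqref{eqn:cubic}.

\par{\bf (Step 3)} This product is scale invariant, so we may take
$$
g_{Y}=\frac{dr^{2}}{1-r^{-4}}+r^{2}\big(\sigma_{1}^{2}+\sigma_{2}^{2}+(1-r^{-4})\sigma_{3}^{2}\big),\qquad r\geq1,
$$
where $(\sigma_{k})$ is the standard orthonormal coframe of $S^{3}/\pm1$. Then $A_{Y}=\pi$. With $s:=r^{2}$, the radial measure is $\frac{\pi^{2}}{2}s\,ds$, and $W$ has eigenvalues $8s^{-3},-4s^{-3},-4s^{-3}$.

The space of $L^{2}$ harmonic $2$-forms on $Y$ is one-dimensional \cite{HHM}. Its generator is an eigenform of $W$ for the eigenvalue $8s^{-3}$, of norm proportional to $s^{-2}$. Our normalization gives $|\alpha_{Y}|^{2}=4\ell^{2}\pi^{-2}s^{-4}$.

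For radial functions $f_{k}$ with integral $Q_{k}(s)$ over $\{r^{2}\leq s\}$, one has
$$
\int_{Y}f_{1}\,Gf_{2}=\frac{1}{2\pi^{2}}\int_{1}^{\infty}\frac{Q_{1}Q_{2}}{s^{2}-1}\,ds.
$$
Here $Q=\ell^{2}(1-s^{-2})$ for $|\alpha_{Y}|^{2}$, and $Q=12\pi^{2}(1-s^{-4})$ for $|W|^{2}$. We get
$$
u_{Y}=\frac{\ell^{4}}{3\pi^{2}},\qquad
w_{Y}=\frac{24\ell^{2}}{5}+\frac{16\ell^{2}}{5}=8\ell^{2},\qquad
\cE_{Y}=\frac{2496\pi^{2}}{35}+\frac{192\pi^{2}}{35}=\frac{384\pi^{2}}{5}.
$$
This proves \eqref{eqn:sing}.
\end{proof}

\section{The automorphic property of $\cE$}\label{sect:5}

\subsection{Theta lifts}\label{subsect:5.1}
For $(z,\xi)\in\mathcal{S}$ and $\lambda\in\Lambda$, write $\ell:=\langle\lambda,\xi\rangle$ and $s:=\lambda_{z}^{2}$. For $j\geq0$, set
$$
h_{j}(\ell,y):=\exp\Big(-\frac{1}{8\pi y}\frac{\partial^{2}}{\partial\ell^{2}}\Big)\ell^{2j},
\qquad
\theta_{j}:=y^{3/2}\sum_{\lambda\in\Lambda}h_{j}(\ell,y)\,e^{-2\pi ys}\,q^{-\lambda^{2}/2}.
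$$
By \cite[Th.\,4.1]{Borcherds}, $\theta_{j}$ transforms with weight $8+2j$ under $SL_{2}(\Z)$.

Let $f\in\eta^{-24}\R[\widehat{E}_{2},E_{4}]$ have weight $-8-2j$. Then $f=\sum_{n\geq-1}c_{n}(y)q^{n}$, where $c_{n}$ is a polynomial in $1/y$ and $|c_{n}(y)|\leq Ce^{C\sqrt{|n|}}$ for $y\geq1$. Let $\mathcal{F}_{T}$ be the part $y\leq T$ of the standard fundamental domain. Integrating first in $x$, we get
\begin{equation}\label{eqn:trunc}
\int_{\mathcal{F}_{T}}f\theta_{j}\,\frac{dx\,dy}{y^{2}}
=\int_{\mathcal{F}_{1}}f\theta_{j}\,\frac{dx\,dy}{y^{2}}
+\sum_{\lambda^{2}\geq-2}\int_{1}^{T}c_{\lambda^{2}/2}(y)\,h_{j}\,e^{-\pi yA(\lambda)^{2}}\frac{dy}{\sqrt{y}}.
\end{equation}
By \eqref{eqn:majorant}, the sum over $\lambda\neq0$ converges for $T=\infty$, locally uniformly on $\mathcal{S}^{o}$ with all derivatives. Hence \eqref{eqn:trunc} has the form $c\sqrt{T}+\Phi_{j}(f)+o(1)$ as $T\to\infty$, where $c$ is a constant. This defines a smooth $O(\Lambda)$-invariant function $\Phi_{j}(f)$ on $\mathcal{S}^{o}$, even in $\xi$. The function $\Phi_{0}(f)$ is the regularized integral \eqref{eqn:lift}.

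Let $L:=-2iy^{2}\partial/\partial\bar\tau$ be the lowering operator. The next lemma is a version along slices of the standard differential identities for theta kernels (cf.\ \cite[Ch.\,4]{Bruinier}).

\begin{lemma}\label{lem:theta}
\begin{itemize}
\item[(1)] On every slice, $(\Delta_{V}-4j^{2}+1)\Phi_{j}(f)=8\pi\,\Phi_{j+1}(Lf)$.
\item[(2)] In the situation of Theorem~\ref{thm:sing}, $A(\delta)\Phi_{j}(f)\to2c_{-1}(\infty)\langle\delta,\xi_{0}\rangle^{2j}$.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf (1)} Let $\lambda_{V}$ be the projection of $\lambda$ to $V$. On $\HH_{V}$ we have $s=\lambda_{V}^{2}+\ell^{2}$, $|d\ell|^{2}=s$ and $\Delta_{V}\ell=3\ell$. Thus $\Delta_{V}=s\,\partial_{\ell}^{2}+3\ell\,\partial_{\ell}$ on functions of $\ell$.

Set $b:=2\pi y$. The Hermite polynomials $h_{j}$ satisfy
\begin{gather*}
\partial_{\ell}^{2}(h_{j}e^{-b\ell^{2}})=4b^{2}h_{j+1}e^{-b\ell^{2}},\qquad
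4b^{2}\partial_{b}h_{j+1}=(2j+2)(2j+1)h_{j},\\
2b\,h_{j+1}=(2b\ell^{2}-2j-1)h_{j}-\ell\,\partial_{\ell}h_{j}.
\end{gather*}
It follows that
$$
(\Delta_{V}-4j^{2}+1)\theta_{j}=-8\pi L\theta_{j+1}.
$$
Indeed, on both sides the term of index $\lambda$ is $y^{3/2}e^{-bs}q^{-\lambda^{2}/2}$ times
$$
4b^{2}s\,h_{j+1}+3\ell\,\partial_{\ell}h_{j}-(6b\ell^{2}+4j^{2}-1)h_{j}.
$$

Since $f\theta_{j+1}$ has weight $2$, Stokes' theorem gives
$$
\int_{\mathcal{F}_{T}}L(f\theta_{j+1})\,\frac{dx\,dy}{y^{2}}=\int_{0}^{1}(f\theta_{j+1})(x+iT)\,dx=c'\sqrt{T}+o(1).
$$
Comparing the constant terms as $T\to\infty$, we get (1).

\par{\bf (2)} In \eqref{eqn:trunc} with $T=\infty$, the only unbounded terms with $\lambda\neq0$ are those with $\lambda=\pm\delta$. The assertion follows from $\int_{0}^{\infty}e^{-\pi yA^{2}}y^{-1/2}dy=1/A$.
\end{proof}

\subsection{A uniqueness theorem}\label{subsect:5.2}
No growth condition at infinity is imposed in the following statement.

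\begin{proposition}\label{prop:unique}
Let $\mathbf{k}=(k_{2},k_{1},k_{0})$ be a triple of smooth $O(\Lambda)$-invariant functions on $\mathcal{S}^{o}$, even in $\xi$, with $k_{0}$ independent of $\xi$. Assume that $\mathbf{k}$ satisfies \eqref{eqn:system} in place of $(u,w,\cE)$, and that $A(\delta)\mathbf{k}\to0$ in the situation of Theorem~\ref{thm:sing}. Then $\mathbf{k}=0$.
\end{proposition}

\begin{proof}
{\bf (Step 1)} Call $V$ \emph{admissible} if $V^{\perp}$ contains no root. This is an open and dense condition. If $V$ is admissible, a wall $H_{\delta}$ meets $\HH_{V}$ in at most one point. In that case $A(\delta)=(-2\delta_{V}^{2})^{1/2}\sinh r$ on $\HH_{V}$, where $r$ is the distance from this point. We show that $\mathbf{k}$ extends smoothly to every $(z_{0},\xi_{0})\in\mathcal{S}$ such that $V_{0}:=z_{0}\oplus\R\xi_{0}$ is admissible.

Choose a small closed ball $D\subset\HH_{V_{0}}$ centered at $z_{0}$ which meets the walls at most at $z_{0}$. Moving it by isometries which depend smoothly on $V$, we get balls $D_{V}\subset\HH_{V}$ for $V$ near $V_{0}$. Their lifts foliate a neighborhood of $(z_{0},\xi_{0})$. They meet only the walls through $z_{0}$, and their boundaries meet no wall.

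Since $D$ is small, the Dirichlet problem for \eqref{eqn:system} on $D_{V}$ is uniquely solvable. Let $\tilde{\mathbf{k}}$ be the solution with the boundary values of $\mathbf{k}$. It is jointly smooth in $V$ and $z\in D_{V}$.

For a dense set of $V$, the projections $\delta_{V},\delta'_{V}$ are linearly independent for all roots $\delta\neq\pm\delta'$ orthogonal to $z_{0}$. For such $V$, each point of $D_{V}$ lies on at most one wall, and $\mathbf{k}=o(1/r)$ near the points which lie on one. In dimension $3$ such a singularity is removable. Hence $\mathbf{k}=\tilde{\mathbf{k}}$ on $D_{V}\cap\Gr^{o}$. By continuity, this holds for all $V$ near $V_{0}$, which gives the extension.

Every $z_{0}\in\Gr$ lies in an admissible $V_{0}$. Thus $k_{0}$ extends smoothly to $\Gr$.

\par{\bf (Step 2)} We have $\Lambda_{\Q}\cong\langle1\rangle^{3}\oplus\langle-1\rangle^{19}$. This space contains $\langle1\rangle^{3}\oplus\langle-7\rangle$, which is anisotropic over $\Q$. Since $SO(\Lambda_{\Q})$ is dense in $SO(\Lambda_{\R})$, the admissible $V$ which are defined and anisotropic over $\Q$ are dense.

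For such $V$, the stabilizer of $V$ in $O(\Lambda)$ acts cocompactly on $\HH_{V}$ \cite{BHC}. By Step 1, $\Delta_{V}k_{2}=15k_{2}$ on the whole of $\HH_{V}$. The maximum principle gives $k_{2}=0$ on $\HH_{V}$. Then $\Delta_{V}k_{1}=3k_{1}$, so $k_{1}=0$ on $\HH_{V}$. By density, $k_{2}$ and $k_{1}$ vanish identically. By continuity, it follows that
\begin{equation}\label{eqn:k0}
\Delta_{V}k_{0}=-k_{0}\qquad\text{on every slice.}
\end{equation}

\par{\bf (Step 3)} The maximum principle does not apply to \eqref{eqn:k0}, so we use compact quotients of larger dimension. Consider the quadratic form
$$
\sqrt{2}\,(x_{1}^{2}+x_{2}^{2}+x_{3}^{2})-(x_{4}^{2}+\dots+x_{9}^{2})
$$
over $\Q(\sqrt{2})$. Its trace form is the sum of three hyperbolic planes and $\langle-2,-4\rangle^{6}$. It is isomorphic to $\langle1\rangle^{3}\oplus\langle-1\rangle^{15}$ and hence embeds in $\Lambda_{\Q}$. Over $\R$ it splits into a space $N$ of signature $(3,6)$ and a negative definite space.

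By \cite{BHC}, the stabilizer of $N$ in $O(\Lambda)$ induces a cocompact lattice $\Gamma$ of $SO_{0}(N)$. The same holds for all $SO(\Lambda_{\Q})$-translates of $N$, and the planes $z$ contained in these translates are dense in $\Gr$. Hence it suffices to prove $k_{0}(z)=0$ for $z\subset N$.

Lift $k_{0}$ to a function $k$ on $\Gamma\backslash SO_{0}(3,6)$, right invariant under $SO(3)\times SO(6)$. Let $Y_{ia}$ $(1\leq i\leq3,\ 1\leq a\leq6)$ be the left invariant vector field of the boost in the plane of the $i$-th positive and the $a$-th negative basis vector. Set
$$
k_{ia}:=Y_{ia}k,\qquad M_{ij}:=\sum_{b}Y_{ib}k_{jb},\qquad M'_{ab}:=\sum_{j}Y_{ja}k_{jb}.
$$
Both matrices are symmetric. By \eqref{eqn:k0} and polarization, $M'_{ab}=-k\,\delta_{ab}$. In particular $\int\sum k_{ia}^{2}=6\int k^{2}$.

The commutation relations of $\mathfrak{so}(3,6)$ give
$$
\sum_{j}Y_{ja}M_{ij}-\sum_{b}Y_{ib}M'_{ab}
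=\sum_{j,b}\big[[Y_{ja},Y_{ib}],Y_{jb}\big]k=-2k_{ia}+5k_{ia}=3k_{ia}.
$$
Multiply by $k_{ia}$, sum over $i,a$, and integrate by parts. We get
$$
-\int|M|^{2}+6\int k^{2}=18\int k^{2}.
$$
Hence $k=0$.
\end{proof}

\subsection{The formula for $\cE$}\label{subsect:5.3}

\begin{theorem}\label{thm:main}
The following identities hold on $\mathcal{S}^{o}$:
\begin{equation}\label{eqn:main}
u=\frac{1}{6\pi}\Phi_{2}\Big(\frac{1}{\eta^{24}}\Big),\quad
w=4\pi\,\Phi_{1}\Big(\frac{\widehat{E}_{2}}{\eta^{24}}\Big),\quad
\cE=\frac{32\pi^{3}}{5}\Phi_{0}\Big(\frac{E_{4}+5\widehat{E}_{2}^{2}}{\eta^{24}}\Big).
\end{equation}
Moreover, $\cW=\frac{\pi}{3}\Phi_{0}\big((E_{4}+11\widehat{E}_{2}^{2})/\eta^{24}\big)$.
\end{theorem}

\begin{proof}
We have $L\widehat{E}_{2}=3/\pi$. By Lemma~\ref{lem:theta}, the right-hand sides of \eqref{eqn:main} satisfy \eqref{eqn:system} and \eqref{eqn:sing}. The left-hand sides do so by Theorems~\ref{thm:pde} and \ref{thm:sing}. Applying Proposition~\ref{prop:unique} to the difference, we get \eqref{eqn:main}.

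Let $\xi_{1},\dots,\xi_{19}$ be an orthonormal basis of $z^{\perp}$. Then $\cW=\frac{1}{2}\sum_{a}w(z,\xi_{a})$. Let $\mathcal{D}:=\frac{1}{2\pi i}\frac{\partial}{\partial\tau}-\frac{k}{4\pi y}$ be the raising operator in weight $k$. Since $\sum_{a}\langle\lambda,\xi_{a}\rangle^{2}=s-\lambda^{2}$, we have $\sum_{a}\theta_{1}(z,\xi_{a})=2\mathcal{D}\theta_{0}$.

We integrate by parts over $\mathcal{F}_{T}$. The boundary term is $O(T^{-1/2})$, so
$$
\cW=-4\pi\,\Phi_{0}\big(\mathcal{D}(\widehat{E}_{2}/\eta^{24})\big).
$$
Ramanujan's identities give $\mathcal{D}\eta^{24}=\widehat{E}_{2}\eta^{24}$ and $12\mathcal{D}\widehat{E}_{2}=\widehat{E}_{2}^{2}-E_{4}$. The formula for $\cW$ follows.
\end{proof}

Since $6E_{4}=11(E_{4}+5\widehat{E}_{2}^{2})-5(E_{4}+11\widehat{E}_{2}^{2})$, Theorem~\ref{thm:A} follows from Theorem~\ref{thm:main}.

\section{The curvature estimate}\label{sect:6}

In this section $c$ and $C$ denote positive constants which do not depend on the metric.

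\subsection{Preliminaries}\label{subsect:6.1}
We use the $\epsilon$-regularity theorem of Cheeger--Tian \cite[Th.\,0.8]{CheegerTian}, which needs no lower volume bound. It gives constants $\epsilon_{0},C_{0}>0$ with the following property. If $\int_{B(p,r)}|{\rm Rm}|^{2}\leq\epsilon_{0}$ on a complete Ricci-flat $4$-manifold, then $|{\rm Rm}|(p)\leq C_{0}r^{-2}$.

\begin{lemma}\label{lem:sup}
Every Ricci-flat $K3$ surface satisfies $\max_{X}|W|\leq C\int_{X}|\nabla W|^{2}$.
\end{lemma}

\begin{proof}
The inequality is scale invariant. If it fails, there are metrics $g_{j}$ and points $o_{j}$ with $\max|W|=|W|(o_{j})=1$ and $\int|\nabla W|^{2}\to0$. Fix $r$ with $C_{0}r^{-2}<1$. By $\epsilon$-regularity,
$$
4\vol B(o_{j},r)\geq\int_{B(o_{j},r)}|{\rm Rm}|^{2}>\epsilon_{0}.
$$
Hence a subsequence of $(X,g_{j},o_{j})$ converges smoothly to a limit with $\nabla W=0$ and $|W|=1$. By \eqref{eqn:weitz}, the limit satisfies $W^{2}=\frac{1}{3}{\rm id}$. This is impossible for a symmetric trace-free $3\times3$ matrix.
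\end{proof}

Set $N(g):=1+\sum_{\lambda\in\Sigma(g)}A(\lambda)^{-1}$.

\begin{lemma}\label{lem:count}
If $g$ has volume one, then $\cE(g)\leq CN(g)$ and $N(g)\leq Cm(g)^{-3}$.
\end{lemma}

\begin{proof}
A non-zero $\lambda\in\Lambda$ with $\|\lambda\|\leq1$ is isotropic, so it lies in $\Sigma(g)$ by \eqref{eqn:majorant}. Hence every ball of radius $1/2$ in $\Lambda_{\R}$ contains at most $N(g)$ lattice points, and
\begin{equation}\label{eqn:count}
\#\{\lambda\in\Lambda;\ \|\lambda\|\leq r\}\leq C(1+r)^{22}N(g).
\end{equation}

We estimate $\cE$ by Theorem~\ref{thm:main} and \eqref{eqn:trunc}. The integral over $\mathcal{F}_{1}$ is at most $C\sum_{\lambda}e^{-\|\lambda\|^{2}}$, which is at most $CN(g)$ by \eqref{eqn:count}. The term $\lambda=0$ contributes a constant. A term with $\lambda\neq0$ and $A(\lambda)\leq1$ has $\lambda\in\Sigma(g)$ and is at most $C/A(\lambda)$.

In each remaining term we have $\lambda^{2}\leq A(\lambda)^{2}/2$ and $\|\lambda\|^{2}\leq A(\lambda)^{2}+2$. Such a term is at most $Ce^{CA(\lambda)-\pi A(\lambda)^{2}}\leq Ce^{-\|\lambda\|^{2}}$, and \eqref{eqn:count} applies again. This proves the first inequality.

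Set $m:=m(g)$. By Minkowski's theorem, the convex body $\{-\lambda_{z^{\perp}}^{2}\leq1,\ A(\lambda)\leq C\}$ contains a non-zero lattice point. By Lemma~\ref{lem:curves}, $m\leq C$.

For $\lambda\in\Sigma(g)$ we have $-\lambda_{z^{\perp}}^{2}\leq5/2$. Divide this ball of $z^{\perp}$ into a bounded number of sets of diameter at most $1$. If $\lambda\neq\lambda'$ project to the same set, then $(\lambda-\lambda')^{2}\geq-1$, so $A(\lambda-\lambda')\geq m$ by Lemma~\ref{lem:curves}. Thus the vectors $\sqrt{2}\lambda_{z}$ belonging to one set form an $m$-separated subset of the shell $\{m\leq|v|\leq1\}\subset\R^{3}$. The sum of $1/|v|$ over such a subset is at most $Cm^{-3}$. This proves the second inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}\label{subsect:6.2}
The lower bound is Lemma~\ref{lem:curves}. Since $G$ is a non-negative operator, $\int_{X}|\nabla W|^{2}\leq30\,\cE(g)$. The upper bounds therefore follow from Lemmas~\ref{lem:sup} and \ref{lem:count}.

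In the situation of Theorem~\ref{thm:sing}, we have $m(g)\leq A(\delta)\to0$, and $m(g)\max|W|$ stays bounded. Hence the exponent $1$ is optimal.

For the exponent $3$, we use the metrics $g_{\epsilon}$ constructed by Foscolo in the proof of \cite[Th.\,1.1]{Foscolo}, with eight Atiyah--Hitchin spaces and sixteen Taub--NUT spaces as bubbles. By construction, they have the following properties as $\epsilon\to0$.
\begin{itemize}
\item[(i)] The volume is comparable to $\epsilon$. Near each of $24$ punctures of $T^{3}/\pm1$, the metric $\epsilon^{-2}g_{\epsilon}$ converges to the corresponding bubble. In particular $\max|W|\geq c\epsilon^{-2}$.
\item[(ii)] The part of $X$ over a small neighborhood of a puncture is diffeomorphic to the bubble.
\item[(iii)] Away from fixed neighborhoods of the punctures, $g_{\epsilon}$ has bounded curvature and is uniformly equivalent to a circle bundle metric $g_{T^{3}}+\epsilon^{2}\theta^{2}$.
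\end{itemize}

The two bubbles are homotopy equivalent to $\R{\rm P}^{2}$ and to a point, so they have no rational second homology. By (ii), every holomorphic curve therefore passes through a point at a definite distance from the punctures.

Unwrap the circle fibers near this point. By (iii), we obtain a ball of fixed radius with bounded geometry, which covers each point of $X$ at most $C/\epsilon$ times. By the monotonicity formula for minimal surfaces, the lifted curve has area at least $c$ in this ball. Hence $m(g_{\epsilon})\geq c\epsilon$. By (i),
$$
\max_{X}|W_{g_{\epsilon}}|\geq c\,\frac{\vol(X,g_{\epsilon})}{m(g_{\epsilon})^{3}}.
$$

This inequality is scale invariant. After rescaling to volume one, we have $\max|W|\geq c\epsilon^{-3/2}$, so $m$ tends to zero by the upper bound already proved. Hence the exponent $3$ is optimal. \qed

\begin{thebibliography}{99}

\bibitem{Anderson}
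Anderson, M.T. {\em The $L^{2}$ structure of moduli spaces of Einstein metrics on $4$-manifolds}, Geom. Funct. Anal. {\bf 2} (1992), 29--89.

\bibitem{BKN}
Bando, S., Kasue, A., Nakajima, H. {\em On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. {\bf 97} (1989), 313--349.

\bibitem{Besse}
Besse, A.L. {\em Einstein Manifolds}, Springer, Berlin (1987).

\bibitem{Borcherds}
Borcherds, R.E. {\em Automorphic forms with singularities on Grassmannians}, Invent. Math. {\bf 132} (1998), 491--562.

\bibitem{BHC}
Borel, A., Harish-Chandra. {\em Arithmetic subgroups of algebraic groups}, Ann. of Math. {\bf 75} (1962), 485--535.

\bibitem{Bruinier}
Bruinier, J.H. {\em Borcherds Products on $O(2,l)$ and Chern Classes of Heegner Divisors}, Lecture Notes in Math. {\bf 1780}, Springer, Berlin (2002).

\bibitem{CheegerTian}
Cheeger, J., Tian, G. {\em Curvature and injectivity radius estimates for Einstein $4$-manifolds}, J. Amer. Math. Soc. {\bf 19} (2006), 487--525.

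\bibitem{CVZ}
Chen, G., Viaclovsky, J., Zhang, R. {\em Collapsing Ricci-flat metrics on elliptic $K3$ surfaces}, Comm. Anal. Geom. {\bf 28} (2020), 2019--2133.

\bibitem{Derdzinski}
Derdzi\'nski, A. {\em Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. {\bf 49} (1983), 405--433.

\bibitem{Foscolo}
Foscolo, L. {\em ALF gravitational instantons and collapsing Ricci-flat metrics on the $K3$ surface}, J. Differential Geom. {\bf 112} (2019), 79--120.

\bibitem{GrossWilson}
Gross, M., Wilson, P.M.H. {\em Large complex structure limits of $K3$ surfaces}, J. Differential Geom. {\bf 55} (2000), 475--546.

\bibitem{HHM}
Hausel, T., Hunsicker, E., Mazzeo, R. {\em Hodge cohomology of gravitational instantons}, Duke Math. J. {\bf 122} (2004), 485--548.

\bibitem{HSVZ}
Hein, H.-J., Sun, S., Viaclovsky, J., Zhang, R. {\em Nilpotent structures and collapsing Ricci-flat metrics on the $K3$ surface}, J. Amer. Math. Soc. {\bf 35} (2022), 123--209.

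\bibitem{Huybrechts}
Huybrechts, D. {\em Lectures on $K3$ Surfaces}, Cambridge Univ. Press, Cambridge (2016).

\bibitem{KKV}
Katz, S., Klemm, A., Vafa, C. {\em M-theory, topological strings and spinning black holes}, Adv. Theor. Math. Phys. {\bf 3} (1999), 1445--1537.

\bibitem{KOP}
Kiritsis, E., Obers, N.A., Pioline, B. {\em Heterotic/type II triality and instantons on $K_{3}$}, J. High Energy Phys. (2000), arXiv:hep-th/0001083.

\bibitem{Kronheimer}
Kronheimer, P.B. {\em A Torelli-type theorem for gravitational instantons}, J. Differential Geom. {\bf 29} (1989), 685--697.

\bibitem{LNSW}
Lerche, W., Nilsson, B.E.W., Schellekens, A.N., Warner, N.P. {\em Anomaly cancelling terms from the elliptic genus}, Nuclear Phys. B {\bf 299} (1988), 91--116.

\bibitem{LiYau}
Li, P., Yau, S.-T. {\em On the parabolic kernel of the Schr\"odinger operator}, Acta Math. {\bf 156} (1986), 153--201.

\bibitem{LSWY}
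Lin, Y.-H., Shao, S.-H., Wang, Y., Yin, X. {\em Supersymmetry constraints and string theory on $K3$}, J. High Energy Phys. (2015), arXiv:1508.07305.

\bibitem{MaYoshikawa}
Ma, S., Yoshikawa, K.-I. {\em $K3$ surfaces with involution, equivariant analytic torsion, and automorphic forms on the moduli space IV: the structure of the invariant}, Compositio Math. {\bf 156} (2020), 1965--2019.

\bibitem{OdakaOshima}
Odaka, Y., Oshima, Y. {\em Collapsing $K3$ Surfaces, Tropical Geometry and Moduli Compactifications of Satake, Morgan--Shalen Type}, MSJ Memoirs {\bf 40} (2021), arXiv:1810.07685.

\bibitem{OuyangTian}
Ouyang, Z., Tian, G. {\em Compactification of metric moduli space of $K3$ surfaces}, preprint (2025), arXiv:2512.13315.

\bibitem{SunZhang}
Sun, S., Zhang, R. {\em Collapsing geometry of hyperk\"ahler $4$-manifolds and applications}, Acta Math. {\bf 232} (2024), 325--424.

\bibitem{Yau}
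Yau, S.-T. {\em On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I}, Comm. Pure Appl. Math. {\bf 31} (1978), 339--411.

\bibitem{Yoshikawa04}
Yoshikawa, K.-I. {\em $K3$ surfaces with involution, equivariant analytic torsion, and automorphic forms on the moduli space}, Invent. Math. {\bf 156} (2004), 53--117.

\bibitem{Yoshikawa12}
Yoshikawa, K.-I. {\em $K3$ surfaces with involution, equivariant analytic torsion, and automorphic forms on the moduli space III: the case $r(M)\geq18$}, Math. Z. {\bf 272} (2012), 175--190.

\end{thebibliography}
\end{document}
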